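\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}

\title{The maximal fluctuation of planar internal DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider internal diffusion limited aggregation on $\Z^2$. For the cluster of $\lfloor\pi n^2\rfloor$ particles released at the origin, we prove that the outradius exceeds $n$, and the inradius falls short of $n$, by
$$\Big(\frac{1}{\sqrt{\pi}}+o(1)\Big)\log n$$
in probability. In particular, the logarithmic upper bound of Jerison, Levine and Sheffield has the correct order. The same asymptotics hold for several point sources, and for extended sources, when the limit shape has analytic boundary and contains the sources in its interior. The proof uses first-order estimates for the discrete Green's function with a pole near the boundary. They show that the edge of the cluster stays within $o(\log n)$ of a logarithmically correlated field.
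\end{abstract}

\maketitle

\section{Introduction}
Let $\rho:\Z^2\to\{0,1,2,\dots\}$ have finite support, and put $\rho(x)$ particles at each site $x$. We call $x$ a \textit{source} if $\rho(x)>0$. The particles are released one at a time, in a fixed order. Each performs a simple random walk until it stands on a site where no earlier particle has settled, and it settles there. The set $A$ of sites occupied at the end is the \textit{internal DLA cluster} of $\rho$.

If $\lfloor \pi n^2\rfloor$ particles start at the origin, then $A$ is close to the disk of radius $n$ \cite{LBG92}. The largest deviation from the circle is at most of order $\log n$ \cite{JLS12} and at least of order $\sqrt{\log n}$ \cite{AG14}. To our knowledge it has remained open which order is correct. We determine both the order and the constant, and we do so for a general class of sources.

\smallskip
\noindent{\bf The sources:} We regard $\Z^2$ as a subset of $\C$. Let $D\subset\C$ be a bounded open set with analytic boundary. Thus $\partial D$ is a finite disjoint union of analytic Jordan curves, with $D$ on one side of each. Let $\mu$ be a finite positive measure carried by a compact set $\mathcal K\subset D$, and define
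$$u(x)=\frac1{2\pi}\int_D\log|x-y|\,dy-\frac1{2\pi}\int\log|x-y|\,\mu(dy).$$
We make two assumptions.
\begin{itemize}
\item[(H1)] $u>0$ in $D$, the value $+\infty$ being allowed, and $u=0$ outside $D$.
\item[(H2)] For each large real $n$, the configuration $\rho=\rho_n$ is supported in $n\mathcal K$, and
$$\Big|\sum_x\rho(x)\varphi(x/n)-n^2\int\varphi\,d\mu\Big|\le Cn$$
for all $1$-Lipschitz functions $\varphi$ with $|\varphi|\le1$.
\end{itemize}
Assumption (H1) says that $D$ is the limit shape which the obstacle problem of Levine and Peres \cite{LP10} associates with $\mu$. Assumption (H2) holds for finitely many point masses $\lambda_i\delta_{x_i}$ if we put $\lfloor\lambda_in^2\rfloor$ particles at a site nearest to $nx_i$. It also holds for sums of indicator functions of smooth domains. The single source is the case where $\mu=\pi\delta_0$ and $D$ is the unit disk.
\smallskip

Let $\Omega=nD$. We write $d(x)$ for the signed distance from $x$ to $\partial\Omega$, taken positive outside $\Omega$, and $\nu=\nabla d$ for the outward normal. The \textit{outer} and \textit{inner errors} of the cluster are
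$$\mathcal O_n=\max_{x\in A}d(x),\qquad \mathcal I_n=\max_{x\in\Z^2\setminus A}(-d(x)).$$
Our main result is as follows.

\begin{theorem}\label{thm}
Assume \emph{(H1)} and \emph{(H2)}. As $n\to\infty$,
$$\frac{\mathcal O_n}{\log n}\to\frac1{\sqrt\pi}\qquad\text{and}\qquad\frac{\mathcal I_n}{\log n}\to\frac1{\sqrt\pi}\qquad\text{in probability.}$$
\end{theorem}

The proof has two steps, and both concern a smoothed version of the height of the cluster. Put $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$, and call $f$ harmonic at $x$ if $\Delta f(x)=0$. Let $a\ge0$ be the potential kernel, normalized by $a(0)=0$ and $\Delta a=1_{\{0\}}$. By \cite[Theorem 4.4.4]{LL10} there is a constant $\kappa$ such that
\begin{equation}\label{pot}
a(x)=\frac1{2\pi}\log|x|+\kappa+O(|x|^{-2}).
\end{equation}
For $y\in\C$, let $a_y(x)$ be the bilinear interpolation at $y$ of the lattice function $y'\mapsto a(x-y')$. For $\xi\in\partial\Omega$ and $\ell>0$ define the \textit{dipole}
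$$H_{\xi,\ell}=a_{\xi+(\ell+1)\nu(\xi)}-a_{\xi+(\ell-1)\nu(\xi)}.$$
Near $\xi$ it resembles the Poisson kernel of a half-plane. For a function $f$ on $\Z^2$ set
$$X(f)=\sum_{x\in A}f(x)-\sum_x\rho(x)f(x).$$
Finally, let $s=\log^4n$, let $\Xi$ be a maximal $(s/2)$-separated subset of $\partial\Omega$, and put $X_\xi=X(H_{\xi,s})$.

The first step shows that $X_\xi$ locates the edge of the cluster near $\xi$.

\begin{proposition}\label{proplocal}
Fix $\epsilon>0$. With probability tending to $1$, the following holds for all $\xi\in\Xi$ and all $x\in\Z^2$ with $|x-\xi|\le s$:
$$d(x)\le X_\xi-\epsilon\log n\ \Longrightarrow\ x\in A,\qquad\quad d(x)\ge X_\xi+\epsilon\log n\ \Longrightarrow\ x\notin A.$$
\end{proposition}

The second step finds the extremes of this field.

\begin{proposition}\label{propmax}
Both $\max_{\xi\in\Xi}X_\xi/\log n$ and $\max_{\xi\in\Xi}(-X_\xi)/\log n$ converge in probability to $1/\sqrt\pi$.
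\end{proposition}

\begin{remark}
For $M$ particles released at the origin, Theorem \ref{thm} says that the difference between the outradius and the inradius is $(\pi^{-1/2}+o(1))\log M$. Here $\pi^{-1/2}=0.564\ldots$. The simulations of Friedrich and Levine \cite{FL13} show logarithmic growth with a fitted slope of about $0.53$.
\end{remark}

\begin{remark}
We also prove that $\mathcal O_n$ and $\mathcal I_n$ are $O(\log n)$ outside an event of arbitrarily small polynomial probability (Proposition \ref{proplog}). We do not treat limit shapes with cusps or double points, and we do not identify the term after $\pi^{-1/2}\log n$.
\end{remark}

Our estimates of the Green's function follow the method of Jiang and Kennedy \cite{JK17}, who computed the first-order correction to harmonic measure for a rotationally invariant walk. They write a discretization error as the Green's function of the walk integrated against the discrete Laplacian of a continuum solution. They control that Green's function near the boundary by subtracting the potential kernel and applying the maximum principle, a device which they credit to Wasow. The outcome is that discretization moves the boundary by a distance comparable to one step. We apply the same two ideas to the simple random walk, with the pole close to the boundary and with $u$ as the continuum solution (Lemmas \ref{lemgreen} and \ref{lemmean}). A shift of one step is negligible compared with $\log n$, and this is why the sharp constant survives.

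Internal DLA goes back to Meakin and Deutch \cite{MD86} and to Diaconis and Fulton \cite{DF91}. For a single source, Lawler \cite{Law95} bounded the errors by $n^{1/3}$ up to logarithms. Logarithmic bounds were obtained by Jerison, Levine and Sheffield \cite{JLS12} and by Asselah and Gaudilli\`ere \cite{AG13a,AG13b}. In dimensions three and higher the order is $\sqrt{\log n}$ \cite{AG13b,JLS13,AG14}. In the plane, the Gaussian limit found in \cite{JLS14} suggests the order $\log n$. That limit concerns finitely many fixed test functions, so it does not give a lower bound of this order. For multiple sources, the shape theorem is due to Levine and Peres \cite{LP10}. The best rate known to us is that of Darrow \cite{Dar24}, who proved a bound of order $n^{2/5}$ lattice spacings for extended sources when the whole deterministic flow is smooth.

We borrow several tools from these papers. The sums $X(f)$ for discrete harmonic $f$, and the use of a test function with a pole just outside the cluster, come from \cite{JLS12}. Testing a vacant site with the Green's function goes back to \cite{LBG92}, and Lemma \ref{lemmart} is close in spirit to the exponential estimates of \cite{AG13a}. Lemma \ref{lemtent} is a weak form of the thin tentacle lemma of \cite{JLS12}. Section \ref{secmax} uses the truncated second moment method for logarithmically correlated fields, as in \cite{Kis15,Ber17}.

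Section \ref{secpre} collects the martingale and Green's function estimates. Section \ref{seclocal} proves a logarithmic bound and then Proposition \ref{proplocal}. Section \ref{secmax} proves Proposition \ref{propmax} and deduces Theorem \ref{thm}. The Appendix contains the proof of Lemma \ref{lemtent}.

\section{Preliminaries}\label{secpre}
Throughout, $n$ is large. Unless we say otherwise, the positive constants $c$ and $C$ depend only on the data in (H1) and (H2). We write $S_k$ for a simple random walk, $B(x,R)$ for an open disk, and $\partial\Lambda$ for the outer vertex boundary of $\Lambda\subset\Z^2$.

\subsection{Two estimates for the cluster}
For a function $f$, let
$$Z(f)=\prod_{x\in A}(1+f(x))\prod_x(1+f(x))^{-\rho(x)}.$$

\begin{lemma}\label{lemmart}
Suppose that $\Delta f\le0$ on $\Lambda\subset\Z^2$, that $\lambda>0$, and that $\lambda|f|\le1/2$ on $\Lambda\cup\partial\Lambda$. Then $E[Z(\lambda f);A\subset\Lambda]\le1$, and for every $y>0$,
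\begin{equation}\label{tail}
P\Big(A\subset\Lambda,\ X(f)\ge y+\lambda\sum_{\Lambda}f^2\Big)\le e^{-\lambda y}.
\end{equation}
\end{lemma}

\begin{proof}
All sources belong to $A$, so we may assume that they lie in $\Lambda$. Run the process one step at a time, and halt it if the moving particle leaves $\Lambda$. Take the product of $1+\lambda f$ over the current positions of all particles, whether settled, moving or waiting, and divide by its initial value. This is a bounded positive supermartingale, and it is a martingale if $f$ is harmonic on $\Lambda$. Call its final value $\bar Z(\lambda f)$.

Every site visited by a particle belongs to $A$. Hence $\bar Z(\lambda f)=Z(\lambda f)$ on $\{A\subset\Lambda\}$, which gives the first assertion. Since $v-v^2\le\log(1+v)\le v$ for $|v|\le1/2$, on this event we have
$$\log Z(\lambda f)\ge\lambda X(f)-\lambda^2\sum_\Lambda f^2.$$
Markov's inequality gives \eqref{tail}.
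\end{proof}

\begin{lemma}\label{lemtent}
There are absolute constants $b,c,C>0$ such that, if $z\in\Z^2$ and $B(z,m)$ contains no source, then
$$P\big(z\in A,\ |A\cap B(z,m)|\le bm^2\big)\le Ce^{-cm^{4/3}}.$$
\end{lemma}

For one source, Lemma A of \cite{JLS12} gives a stronger bound. The Appendix has a short proof for arbitrary sources.

The cluster lies within distance $Cn^2$ of the origin. So for fixed $\epsilon,p>0$, a union bound shows that the following holds with probability at least $1-n^{-p}$:
\begin{equation}\label{thick}
\begin{gathered}
|A\cap B(x,R)|>bR^2\text{ for all }x\in A\text{ and all integers }R\in[\epsilon\log n,n^{2/3}]\\
\text{such that }B(x,R)\text{ contains no source.}
\end{gathered}
\end{equation}

\subsection{The dipoles}
Fix a small $\delta>0$. In the strip $\{|d|\le\delta n\}$ the function $d$ is smooth with $|\nabla^2d|\le C/n$, and this strip is at distance at least $\delta n$ from $n\mathcal K$. Since $d$ is $1$-Lipschitz everywhere,
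\begin{equation}\label{geom}
|d(x)-d(p)-(x-p)\cdot\nu(p)|\le C|x-p|^2/n\qquad\text{if }|d(p)|\le\delta n/2,\ x\in\C.
\end{equation}
We also use the following count. For $1\le m\le\delta n/2$ and $R\ge1$, a disk of radius $R$ contains at most $CmR$ sites with $|d|\le m$. Set
$$\Omega_t=\{x\in\Z^2:d(x)<t\},\qquad\langle f,g\rangle=\sum_{\Omega_0}fg,\qquad Q(f)=\langle f,f\rangle,\qquad\sigma^2=\frac1{2\pi}.$$

Bilinear interpolation reproduces affine functions. Therefore \eqref{pot} gives $a_y(x)=\frac1{2\pi}\log|x-y|+\kappa+O(|x-y|^{-2})$ for $|x-y|\ge3$, and $a_y$ is harmonic there. In particular, for a unit vector $e$ and $|x-\zeta|\ge4$,
\begin{equation}\label{dipole}
a_{\zeta+e}(x)-a_{\zeta-e}(x)=\frac{(\zeta-x)\cdot e}{\pi|x-\zeta|^2}+O(|x-\zeta|^{-2}).
\end{equation}

\begin{lemma}\label{lemcov}
Let $\xi,\xi'\in\partial\Omega$ and $\ell,\ell'\in[s,\delta n/2]$. Then $H_{\xi,\ell}$ is harmonic on $\{d\le s/2\}$. On this set, with $r=|x-\xi|$,
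\begin{equation}\label{Hbound}
|H_{\xi,\ell}(x)|\le\frac{C}{\ell+r},\qquad H_{\xi,\ell}(x)=\frac{(\xi-x)\cdot\nu(\xi)}{\pi r^2}+O\Big(\frac{\ell}{r^2}\Big).
\end{equation}
Moreover,
\begin{equation}\label{cov}
\langle H_{\xi,\ell},H_{\xi',\ell'}\rangle=\sigma^2\log\frac{n}{\ell+\ell'+|\xi-\xi'|}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
The point $\zeta=\xi+\ell\nu(\xi)$ has $d(\zeta)=\ell$. Thus $|x-\zeta|\ge\max(\ell/2,r-\ell)$ when $d(x)\le s/2$, and \eqref{Hbound} follows from \eqref{dipole}.

Let $R=\ell+\ell'+|\xi-\xi'|$. The numbers $\ell+|x-\xi|$ and $\ell'+|x-\xi'|$ add up to at least $R$, so
$$|H_{\xi,\ell}(x)H_{\xi',\ell'}(x)|\le\frac CR\Big(\frac1{\ell+|x-\xi|}+\frac1{\ell'+|x-\xi'|}\Big).$$
Hence the sites with $r\le4R$ contribute $O(1)$ to \eqref{cov}.

For $r>4R$ we use $|\nu(\xi)-\nu(\xi')|\le CR/n\le CR/r$. The product then equals $\pi^{-2}r^{-2}\cos^2\theta+O(R/r^3)$, where $\theta$ is the angle between $\xi-x$ and $\nu(\xi)$. By \eqref{geom}, $\Omega$ differs from its tangent half-plane at $\xi$ only where $|\cos\theta|\le Cr/n$. Within $\{r\le Cn\}$ that region contributes $O(1)$. The sum over the half-plane with $4R<r\le Cn$ is $\pi^{-2}(\pi/2)\log(n/R)+O(1)$.
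\end{proof}

\subsection{The Green's function near the boundary}
Let $|t|\le n^{3/4}$ and $z\in\Omega_t$, and let $\tau$ be the exit time of the walk from $\Omega_t$. Let $G(x)=G_t(x,z)$ be one quarter of the expected number of visits to $x$ before $\tau$, starting from $z$. Then $G$ vanishes outside $\Omega_t$, and $\Delta G=-1_{\{z\}}$ in $\Omega_t$. In particular, $\Delta G\ge0$ on $\Z^2\setminus\{z\}$. Optional stopping gives
\begin{equation}\label{green}
\sum_{\Omega_t}G\,\Delta F=E^zF(S_\tau)-F(z)
\end{equation}
for every function $F$. We always have $G\le C\log n$ and $\sum G\le Cn^2$.

We write $j=t-d(z)$ for the depth of the pole. The pair $(t,z)$ is \textit{admissible} if $j_0\le j\le n^{3/4}$, where $j_0$ is a sufficiently large constant.

\begin{lemma}\label{lemgreen}
Let $(t,z)$ be admissible, and put $z^*=z+2j\nu(z)$ and $r=|x-z|$. For $x\in\Omega_t$,
\begin{equation}\label{image}
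\big|G(x)-a_{z^*}(x)+a(x-z)\big|\le C\Big(\frac1{r+j}+\frac jn\Big).
\end{equation}
Consequently,
\begin{gather}
G(x)\le C\log\Big(1+\frac{j}{1+r}\Big),\qquad\sum G\le Cjn,\qquad\sum G^2\le Cj^2\log n,\label{Gup}\\
\sum_{|d|\le m}G\le Cjm\log n\qquad\text{for }1\le m\le\delta n/2,\label{Glayer}\\
G(x)\ge c\qquad\text{if }j/2\le r\le5j\text{ and }d(x)\le d(z).\label{Glow}
\end{gather}
\end{lemma}

\begin{proof}
Write $\nu=\nu(z)$, $p=z+j\nu$ and $\phi(x)=a_{z^*}(x)-a(x-z)$. Then $d(p)=t$ and $d(z^*)=t+j$. The function $\phi-G$ is harmonic in $\Omega_t$ and equals $\phi$ on $\partial\Omega_t$. Also,
\begin{equation}\label{squares}
|x-z^*|^2-|x-z|^2=4j\,(p-x)\cdot\nu .
\end{equation}

Let $x\in\partial\Omega_t$, so that $t\le d(x)<t+1$. Then $r\ge j$, and $|x-z^*|$ is comparable to $r$. By \eqref{geom}, $|(p-x)\cdot\nu|\le1+Cr^2/n$. Hence \eqref{squares} gives
$$|\phi(x)|\le C(j/r^2+j/n).$$
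The dipole $\psi=a_{z^*+\nu}-a_{z^*-\nu}$ is harmonic in $\Omega_t$. If $j_0$ is large, \eqref{dipole} gives $\psi\ge cj/r^2-C/n$ on $\partial\Omega_t$. So there are constants $C',C''$ with
$$|\phi-G|\le C'\psi+C''j/n$$
on $\partial\Omega_t$. By the maximum principle the same bound holds in $\Omega_t$. There $|x-z^*|\ge(r+j)/4$, so $\psi\le C/(r+j)$. This proves \eqref{image}.

The first bound in \eqref{Gup} follows from \eqref{image}, since $|x-z^*|\le r+2j$ and $r\le Cn$. It implies $G\le Cj/(1+r)$, and summing gives the rest of \eqref{Gup} and \eqref{Glayer}.

In the situation of \eqref{Glow}, inequality \eqref{geom} gives $(p-x)\cdot\nu\ge j/2$. By \eqref{squares}, $\phi(x)$ is then at least a positive constant minus $O(j^{-2})$. The error in \eqref{image} is $O(1/j_0+n^{-1/4})$.
\end{proof}

The next lemma is an approximate mean value property for $G$.

\begin{lemma}\label{lemmean}
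\emph{(a)} If $(t,z)$ is admissible and $m=j+|t|$, then
$$\sum_{\Omega_t}G-\sum\rho\,G=j\Big(t-\frac j2\Big)+O\Big(m+\frac{m^3}n\Big).$$
\emph{(b)} If $(t,z)$ is admissible, $t'\le d(z)$ and $m=j+|t|+|t'|\le n^{3/4}$, then
$$\sum_{\Omega_{t'}}G-\sum\rho\,G\ge jt'-C\Big(m+\frac{m^3\log n}n\Big).$$
\emph{(c)} If $t=0$ and $j>n^{3/4}$, then $\sum\rho\,G-\sum_{\Omega_0}G\ge cn^{3/2}$.
\end{lemma}

\begin{proof}
By the Cauchy--Kovalevskaya theorem, there is an analytic function $v$ near $\partial D$ with Laplacian $1$ and with $v=|\nabla v|=0$ on $\partial D$. The function $u$ is $C^1$ near $\partial D$, and by (H1) it has the same Cauchy data. Hence $u=v$ on the inner side of $\partial D$. It follows that
$$w(x)=\frac1{2\pi}\int_D\log|x-y|\,dy,\qquad x\in D,$$
extends to a smooth function with Laplacian $1$ in a neighborhood of $\bar D$. We take $\delta$ so small that $v(x/n)$ and $w(x/n)$ are defined for $|d(x)|\le\delta n$. In this strip,
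$$n^2v(x/n)=\tfrac12d(x)^2+O(|d(x)|^3/n).$$

Define
$$V(x)=n^2w(x/n)-\sum_y\rho(y)\Big(a(x-y)-\kappa-\frac{\log n}{2\pi}\Big).$$
Taylor's formula gives $\Delta V=1-\rho+O(n^{-2})$. By \eqref{green},
\begin{equation}\label{Vid}
\sum_{\Omega_t}G-\sum\rho\,G=E^zV(S_\tau)-V(z)+O(1).
\end{equation}
In the strip, \eqref{pot} gives $V(x)=n^2v(x/n)+e(x)+O(1)$, where
$$2\pi e(x)=n^2\int\log|x/n-y|\,\mu(dy)-\sum_y\rho(y)\log|x/n-y/n|.$$
By (H2), $|\nabla^ke|\le Cn^{1-k}$ in the strip for $k=0,1,2$.

(a) Expand $e$ about $z$. The remainder after the linear term is $O(|x-z|^2/n)$. We have $E^z(S_\tau-z)=0$ and $E^z|S_\tau-z|^2=4\sum G\le Cjn$. Hence $E^ze(S_\tau)-e(z)=O(j)$. Since $t\le d(S_\tau)<t+1$, the right side of \eqref{Vid} equals
$$\tfrac12t^2-\tfrac12(t-j)^2+O(m+m^3/n).$$

(b) Let $F(x)=\frac12\big((d(x)-t'+1)^+\big)^2$ and let $x\in\Omega_t$. If $d(x)\le t'-2$, then $\Delta F(x)=0$. Otherwise $|\Delta d(x)|\le C/n$, and convexity gives $\Delta F(x)\ge-Cm/n$. If $d(x)\ge t'$, then more precisely
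$$\Delta F(x)=(d(x)-t'+1)\Delta d(x)+\frac12\sum_{y\sim x}(d(y)-d(x))^2=1+O(m/n).$$
By \eqref{green} and \eqref{Glayer},
\begin{align*}
\sum_{d\ge t'}G&\le\frac12(t-t'+2)^2-\frac12(t-t'-j+1)^2+\frac{Cm^3\log n}n\\
&\le j\Big(t-t'-\frac j2\Big)+C\Big(m+\frac{m^3\log n}{n}\Big).
\end{align*}
Subtract this from (a).

(c) Here $V(S_\tau)=O(n)$, so it suffices to show that $V(z)\ge cn^{3/2}$. If $j\le\delta n$ and $\delta$ is small, then $V(z)\ge j^2/4-Cn$, which is enough.

For $j>\delta n$, let $u_\eta$ be defined like $u$, with $\log\max(|x-y|,\eta)$ in the integral against $\mu$. These functions are continuous, and they increase to $u$ as $\eta\downarrow0$. By (H1) and compactness, there is an $\eta$ for which $u_\eta\ge c$ at all points of $D$ at distance at least $\delta$ from $\partial D$. Uniformly in $x$,
$$a(x)\le\kappa+\frac1{2\pi}\log\max(|x|,\eta n)+o(1).$$
So (H2) gives $V(z)\ge n^2(u_\eta(z/n)-o(1))\ge cn^2/2$.
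\end{proof}

\section{Proof of Proposition \ref{proplocal}}\label{seclocal}
\subsection{A logarithmic bound}
We first confine the edge of the cluster to a layer of logarithmic width.

\begin{proposition}\label{proplog}
For every $p>0$ there is a constant $C_1$ such that, with $L=C_1\log n$ and $n$ large,
$$P(\Omega_{-L}\subset A\subset\Omega_L)\ge1-n^{-p}.$$
\end{proposition}

\begin{proof}
We begin with the inner bound. Let $z\in\Omega_0$, $G=G_0(\cdot,z)$ and $j=-d(z)$. We apply \eqref{tail} with $f=-G$ and $\Lambda=\Z^2\setminus\{z\}$. Note that
$$X(-G)\ge\sum\rho\,G-\sum_{\Omega_0}G.$$
If $\log n\le j\le n^{3/4}$, the right side is at least $j^2/4$ by Lemma \ref{lemmean}(a). Take $\lambda$ to be a small multiple of $1/\log n$ and use \eqref{Gup}. This gives
$$P(z\notin A)\le\exp(-cj^2/\log n).$$
If $j>n^{3/4}$, use Lemma \ref{lemmean}(c) and $\sum G^2\le Cn^2\log^2n$, and take $\lambda$ to be a small multiple of $n^{-1/2}\log^{-2}n$. This gives $P(z\notin A)\le\exp(-cn/\log^2n)$. Thus there is a constant $C_0=C_0(p)$ such that, with $L_0=C_0\log n$, we have $\Omega_{-L_0}\subset A$ with probability at least $1-n^{-p-1}$.

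For the outer bound, assume this inclusion and assume \eqref{thick} with $\epsilon=1$. Since $u$ vanishes near infinity, $\mu(\C)$ is the area of $D$. So (H2) gives $|A\setminus\Omega_0|\le Cn\log n$. By \eqref{thick} with $R=\lfloor n^{2/3}\rfloor$, it follows that $\mathcal O_n\le n^{2/3}$.

Suppose that $m=\lceil\mathcal O_n\rceil\ge L$, and let $x\in A$ satisfy $d(x)>m-1$. Let $z$ be a site nearest to $x+(2m-d(x))\nu(x)$. Put $t=d(z)+m$ and $G=G_t(\cdot,z)$, so that $j=m$. The disk $B(x,\lfloor m/2\rfloor)$ lies outside $\Omega$. It contains more than $b\lfloor m/2\rfloor^2$ sites of $A$, and $G\ge c$ at each of them by \eqref{Glow}. Lemma \ref{lemmean}(b) with $t'=-L_0$ now gives
$$X(G)\ge cb\lfloor m/2\rfloor^2-mL_0-C\Big(m+\frac{m^3\log n}n\Big)\ge c_1m^2,$$
provided that $C_1$ is large compared with $C_0$. The constant $c_1>0$ does not depend on $C_1$.

On the other hand, fix $m$ and $x$. Then $G$ is deterministic and is harmonic on $\Lambda=\{d\le m\}$. Apply \eqref{tail} and \eqref{Gup}, with $\lambda$ a small multiple of $1/\log n$. We get
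$$P(A\subset\Lambda,\ X(G)\ge c_1m^2)\le\exp(-cm^2/\log n)\le n^{-cC_1^2}.$$
There are $O(n^3)$ pairs $(m,x)$, so the result follows when $C_1$ is large.
\end{proof}

From now on we fix $C_1\ge10$ such that the event
$$\cG=\{\Omega_{-L}\subset A\subset\Omega_L\},\qquad L=C_1\log n,$$
has probability at least $1-n^{-5}$. Constants may now depend on $C_1$.

\subsection{Comparison of the Green's function with a dipole}
The gain in the next lemma is that $\log\log n$ appears, although each of the two functions has squared norm of order $\log n$.

\begin{lemma}\label{lemcomp}
Let $\xi\in\partial\Omega$, $|z-\xi|\le4s$, $|t|\le4L$ and $\sqrt{\log n}\le j\le L$. Then
\begin{gather}
\sum_{\Omega_L}\big(H_{\xi,s}-G/j\big)^2\le C\log\log n,\label{ltwo}\\
\sum_{x:\ d(x)\ge-L,\ |x-z|>s}G(x)\le C.\label{far}
\end{gather}
\end{lemma}

\begin{proof}
Let $r=|x-z|$ and $\nu=\nu(z)$. Both $|H_{\xi,s}|$ and $G/j$ are at most $C/(1+r)$, so the sites with $r\le10s$ contribute $O(\log s)$ to \eqref{ltwo}. For $r>10s$ and $x\in\Omega_t\cap\Omega_L$, estimates \eqref{Hbound} and \eqref{image} show that both functions equal
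$$\frac{(z-x)\cdot\nu}{\pi r^2}+O\Big(\frac s{r^2}+\frac1{jr}+\frac1n\Big).$$
These sites contribute $O(1+j^{-2}\log n)=O(1)$. On $\Omega_L\setminus\Omega_t$ we have $G=0$, and the sum of $H_{\xi,s}^2$ over this layer is $O(L/s)$. This proves \eqref{ltwo}.

Let $\tau'$ be the exit time from $\Omega_t\cap B(z,s)$ of the walk started at $z$. Consider the martingale $Y_k=j+2-(S_k-z)\cdot\nu$. By \eqref{geom}, $0\le Y_k\le Cs$ for $k\le\tau'$. Since $Y_k^2-k/2$ is also a martingale,
$$E^z|S_{\tau'}-z|^2=E^z\tau'\le2E^zY_{\tau'}^2\le Cs\,E^zY_{\tau'}\le CLs.$$
So the walk reaches distance $s$ from $z$ before time $\tau$ with probability at most $CL/s$.

From any site of the layer $\{-L\le d<t\}$, the expected number of visits to this layer before $\tau$ is at most $CL^2\log n$. This follows from $G_t\le G_{t+j_0}$ and \eqref{Glayer}. By the strong Markov property, the sum in \eqref{far} is at most $CL^3\log n/s\le C$.
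\end{proof}

\subsection{Proof of Proposition \ref{proplocal}}
We may assume that $\epsilon<1$. Let $\eta\in(0,\epsilon/2)$ be a small constant, to be chosen at the end. We work on $\cG$ and discard several further events, whose total probability tends to $0$.

By Lemma \ref{lemcov}, $\sum_{\Omega_L}H_{\xi,s}^2\le\log n$. Applying \eqref{tail} to $\pm H_{\xi,s}$ with $\lambda=1$ and $y=2\log n$, we may assume that
\begin{equation}\label{apriori}
|X_\xi|\le3\log n\qquad\text{for all }\xi\in\Xi.
\end{equation}
We also assume \eqref{thick}, with $\epsilon/2$ in place of $\epsilon$.

\medskip
\noindent\textit{Occupied sites.} Let $\xi\in\Xi$, and let $z$ be a site with $|z-\xi|\le4s$ and $|d(z)|\le L$. Put $j=\eta\log n$, $t=d(z)+j$ and $G=G_t(\cdot,z)$. The function $f=H_{\xi,s}-G/j$ satisfies $\Delta f\le0$ on $\Lambda=\Omega_L\setminus\{z\}$. By \eqref{Hbound} and \eqref{Gup}, it is uniformly $o(1)$ on $\Lambda\cup\partial\Lambda$.

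Apply \eqref{tail} with $\lambda=8/\eta$ and $y=\frac12\eta\log n$, and use \eqref{ltwo}. Outside an event of probability $n^{-4}$, we find that $z\notin A$ implies $X(f)\le\eta\log n$. In that case Lemma \ref{lemmean}(a) gives
$$X_\xi\le\frac{X(G)}j+\eta\log n\le t-\frac j2+O\Big(\frac Lj\Big)+\eta\log n<d(z)+2\eta\log n.$$
There are $O(n^2)$ pairs $(\xi,z)$. Sites with $d(z)<-L$ are occupied on $\cG$, and sites with $d(z)>L$ have $d(z)>X_\xi$ by \eqref{apriori}. So we may assume, for all $\xi\in\Xi$, that
\begin{equation}\label{inner}
|z-\xi|\le4s\ \text{ and }\ d(z)\le X_\xi-2\eta\log n\quad\Longrightarrow\quad z\in A.
\end{equation}
This contains the first assertion of the proposition.

\medskip
\noindent\textit{Vacant sites.} By \eqref{apriori} and the definition of $\cG$, it is enough to consider $\xi\in\Xi$ and sites $x$ with $|x-\xi|\le s$ and $|d(x)|\le L$. Let $z$ be a site nearest to $x+(2L-d(x))\nu(x)$, so that $|z-\xi|\le2s$. Put $t=d(z)+L$ and $G=G_t(\cdot,z)$, so that $j=L$. Now $G/L-H_{\xi,s}$ is harmonic on $\Omega_L$. By \eqref{tail} and \eqref{ltwo}, as above, we may assume for all pairs $(\xi,x)$ that
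\begin{equation}\label{XGup}
X(G)\le L(X_\xi+\eta\log n).
\end{equation}

Let $t'=X_\xi-2\eta\log n$. By \eqref{inner}, every site of $\Omega_{t'}\setminus A$ is at distance more than $s$ from $z$. On $\cG$ it also satisfies $d\ge-L$. So \eqref{far} gives $\sum_{\Omega_{t'}\setminus A}G\le C$. Lemma \ref{lemmean}(b) is deterministic and may be applied with the random level $t'$. It yields
$$X(G)\ge Lt'-CL+\sum_{A\setminus\Omega_{t'}}G.$$
Comparing with \eqref{XGup}, we obtain
\begin{equation}\label{excess}
\sum_{A\setminus\Omega_{t'}}G\le4\eta L\log n=4\eta C_1\log^2n.
\end{equation}

Suppose that $x\in A$ and $d(x)\ge X_\xi+\epsilon\log n$. Let $R=\lfloor\epsilon\log n\rfloor$. The disk $B(x,R)$ misses $\Omega_{t'}$. By \eqref{thick} it contains more than $bR^2$ sites of $A$, and $G\ge c$ at each of them by \eqref{Glow}. This contradicts \eqref{excess} if we choose $\eta<cb\epsilon^2/(8C_1)$. \qed

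\section{Proof of Proposition \ref{propmax}}\label{secmax}
In this section constants may also depend on the fixed parameters introduced in the proof.

Let $f$ be a linear combination, with bounded coefficients, of at most six dipoles $H_{\xi,\ell}$ with $\ell\in[s,\delta n/2]$. It is harmonic on $\Omega_L$. By \eqref{Hbound}, $|f|\le C/s$ on $\Omega_{L+1}$ and $|f|\le C/n$ at the sources. Moreover, the three sums
$$\sum\rho f^2,\qquad\sum_{\Omega_L}|f|^3,\qquad\sum_{|d|\le L+1}f^2$$
are bounded. Expanding the logarithm and using Lemma \ref{lemmart}, we get
\begin{equation}\label{laplace}
\log Z(f)=X(f)-\tfrac12Q(f)+O(1)\ \text{ on }\cG,\qquad E[e^{X(f)};\cG]\le Ce^{Q(f)/2}.
\end{equation}
The argument below applies equally after all dipoles are replaced by their negatives. So we only treat $\max_\xi X_\xi$.

\medskip
\noindent\textit{Upper bound.} Take $f=2\sqrt\pi H_{\xi,s}$, so that $Q(f)/2\le\log n+O(1)$ by \eqref{cov}. Then \eqref{laplace} gives
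$$P\big(\cG,\ X_\xi\ge(1+\epsilon)\pi^{-1/2}\log n\big)\le Cn^{-1-2\epsilon}.$$
Since $|\Xi|\le Cn$, the upper bound follows.

\medskip
\noindent\textit{Lower bound.} Fix $0<\lambda<2\sqrt\pi$, so that $\gamma=\lambda^2\sigma^2<2$. Fix an integer $N\ge3$ and a number $\eta\in(0,1)$ with
\begin{equation}\label{eta}
\lambda\eta<(1-\gamma/2)/N.
\end{equation}
Put $s_k=n^{1-k/N}$ for $1\le k<N$, and $s_N=s$. Define
$$f_{\xi,k}=H_{\xi,s_k}-H_{\xi,s_1},\qquad f_\xi=f_{\xi,N},\qquad T_k=\log\frac{s_1}{s_k}\le\frac{k-1}N\log n.$$
With $R=|\xi-\xi'|$, formula \eqref{cov} gives
\begin{equation}\label{fcov}
\langle f_{\xi,k},f_{\xi',k'}\rangle=\sigma^2\log\frac{s_1+R}{s_k+s_{k'}+R}+O(1).
\end{equation}
Let
$$\mathcal E_\xi=\cG\cap\bigcap_{k=2}^N\big\{|X(f_{\xi,k})-\lambda\sigma^2T_k|\le\eta\log n\big\},\qquad W=\frac1{|\Xi|}\sum_{\xi\in\Xi}Z(\lambda f_\xi)1_{\mathcal E_\xi}.$$
We will show that $EW\ge1-o(1)$ and $EW^2\le1+o(1)$.

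For the first moment, let $g=\lambda f_\xi$. Consider the stopped product $\bar Z$ from the proof of Lemma \ref{lemmart}, with $\Lambda=\Omega_L$. Since $g$ is harmonic there, $E\bar Z(g)=E\bar Z(2g)=1$. In $\bar Z$ the factors of the waiting particles cancel, and the other particles stand at distinct sites of $\Omega_{L+1}$. Since $1+2g\le(1+g)^2\le(1+2g)e^{2g^2}$, we have
$$\bar Z(g)^2\le\bar Z(2g)\exp\Big(2\sum_{\Omega_{L+1}}g^2\Big)\le Cn^4\bar Z(2g).$$
Recall that $P(\cG^c)\le n^{-5}$. The Cauchy--Schwarz inequality therefore gives
$$E[Z(\lambda f_\xi);\cG]\ge1-Cn^{-1/2}.$$
For $\theta=\pm\eta$, \eqref{laplace} and \eqref{fcov} give
$$E\big[Z(\lambda f_\xi)\,e^{\theta(X(f_{\xi,k})-\lambda\sigma^2T_k)};\cG\big]\le Ce^{\eta^2\sigma^2T_k/2}\le Cn^{\eta^2/2}.$$
By Markov's inequality, $E[Z(\lambda f_\xi);\cG\setminus\mathcal E_\xi]\le Cn^{-\eta^2/2}$. Hence $EW\ge1-o(1)$.

For the second moment, note that for $R'\ge s$ the proportion of pairs in $\Xi^2$ with $R\le R'$ is at most $CR'/n$. We distinguish two cases.

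Suppose first that $R\ge s_1$. By \eqref{Hbound}, $|f_\xi(x)|\le Cs_1^{1/2}(1+|x-\xi|)^{-3/2}$ on $\Omega_L$. Therefore
$$\sum_{\Omega_L}|f_\xi f_{\xi'}|+\sum\rho\,|f_\xi f_{\xi'}|\le Cs_1/R.$$
For small numbers $g$ and $g'$ we have $(1+g)(1+g')=(1+g+g')e^{O(|gg'|)}$. So Lemma \ref{lemmart} gives
$$E[Z(\lambda f_\xi)Z(\lambda f_{\xi'});\cG]\le e^{Cs_1/R}E[Z(\lambda f_\xi+\lambda f_{\xi'});\cG]\le e^{Cs_1/R}.$$
The proportion of pairs with $R\le s_1\log n$ tends to $0$. Thus the pairs with $R\ge s_1$ contribute at most $1+o(1)$ to $EW^2$.

Suppose next that $R<s_1$. Let $k\ge2$ be the smallest index with $s_k\le R$, and let $k=N$ if there is none. Then $R<s_{k-1}$. By \eqref{fcov},
$$\langle f_\xi,f_{\xi'}\rangle=\langle f_{\xi,k},f_{\xi'}\rangle+O(1),$$
while $\langle f_{\xi,k},f_\xi\rangle$ and $Q(f_{\xi,k})$ both equal $\sigma^2T_k+O(1)$. Hence
$$Q(f_\xi+f_{\xi'}-f_{\xi,k})-Q(f_\xi)-Q(f_{\xi'})=-\sigma^2T_k+O(1).$$
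On $\mathcal E_\xi$ we have $1\le\exp(-\lambda X(f_{\xi,k})+\gamma T_k+\lambda\eta\log n)$. Inserting this factor and using \eqref{laplace}, we find
$$E[Z(\lambda f_\xi)Z(\lambda f_{\xi'});\mathcal E_\xi]\le Ce^{\gamma T_k/2}\,n^{\lambda\eta}.$$
The proportion of pairs with a given $k$ is at most $Cn^{-(k-1)/N}$. So the pairs with $R<s_1$ contribute at most
$$C\sum_{k=2}^Nn^{\lambda\eta-(1-\gamma/2)(k-1)/N},$$
which tends to $0$ by \eqref{eta}. This proves that $EW^2\le1+o(1)$.

It follows that $P(W>0)\ge(EW)^2/EW^2\to1$. So with probability tending to $1$, some $\xi\in\Xi$ satisfies
$$X(f_\xi)\ge\lambda\sigma^2T_N-\eta\log n.$$
It remains to restore the coarsest scale. By \eqref{laplace} with $f=-\sqrt NH_{\xi,s_1}$,
$$P\big(\cG,\ X(H_{\xi,s_1})\le-2N^{-1/2}\log n\big)\le Cn^{-2+\sigma^2/2}.$$
The sum of this bound over $\Xi$ tends to $0$. Since $X_\xi=X(f_\xi)+X(H_{\xi,s_1})$, with probability tending to $1$ we have
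$$\frac{\max_\xi X_\xi}{\log n}\ge\frac{\lambda}{2\pi}\Big(1-\frac1N\Big)-\eta-\frac2{\sqrt N}-o(1).$$
Let $\eta\downarrow0$, then $N\to\infty$, and then $\lambda\uparrow2\sqrt\pi$. \qed

\begin{proof}[Proof of Theorem \ref{thm}]
Fix $\epsilon\in(0,1)$, and assume $\cG$, \eqref{apriori} and the conclusion of Proposition \ref{proplocal}. Every site with $|d|\le L$ is within distance $s$ of $\Xi$. Hence $\mathcal O_n\le\max_\xi X_\xi+\epsilon\log n$.

Conversely, for each $\xi\in\Xi$, a site nearest to $\xi+(X_\xi-\epsilon\log n-1)\nu(\xi)$ is occupied. Hence $\mathcal O_n\ge\max_\xi X_\xi-\epsilon\log n-2$. In the same way,
$$\big|\mathcal I_n-\max_\xi(-X_\xi)\big|\le\epsilon\log n+2.$$
The theorem now follows from Proposition \ref{propmax}.
\end{proof}

\section{Appendix}
We prove Lemma \ref{lemtent} by following the number of particles that cross successive shells, an approach used in \cite{JLS12,AG13b}. We need one fact about a single walk.

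\begin{lemma}\label{lemescape}
There is an absolute constant $w_0\ge1$ with the following property. Let $M\ge1$ and $w=w_0\sqrt M$, and suppose that $F\subset\Z^2$ has at most $M$ points in $B(x,w)$. Then, with probability at least $3/4$, a walk from $x$ visits a site outside $F$ before it leaves $B(x,w)$.
\end{lemma}

\begin{proof}
Let $k=\lfloor w^2/8\rfloor$. By Doob's inequality, the walk leaves $B(x,w)$ within $k$ steps with probability at most $1/8$. Also $P^x(S_k\in F\cap B(x,w))\le CM/k\le1/8$ if $w_0$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemtent}]
We choose $b$ small, and we may then assume that $m$ is large. Let $\bar B_R$ be the closed disk of radius $R$ about $z$. Let $\cN(R)$ be the number of particles that visit $\bar B_R$, up to and including the step at which they settle. Each occupied site of $\bar B_R$ accounts for a different one of these particles.

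Put $M_0=\lceil bm^2\rceil$, so that $w_0\sqrt{M_0}\le m/2$. Suppose that a particle enters $\bar B_{m/2}$ while at most $M_0$ sites of $B(z,m)$ are occupied. By Lemma \ref{lemescape}, it settles in $B(z,m)$ with conditional probability at least $3/4$. Apply Azuma's inequality to the first $2M_0$ particles that enter $\bar B_{m/2}$. This gives
\begin{equation}\label{app1}
P\big(\cN(m/2)>2M_0,\ |A\cap B(z,m)|\le bm^2\big)\le e^{-cM_0}.
\end{equation}

Next let $M\ge1$, $w=w_0\sqrt M$ and $3w\le R\le m/2$. Consider one of the first $\lfloor M\rfloor$ particles to visit $\bar B_R$. While it moves, fewer than $M$ sites of $\bar B_R$ are occupied. To reach $\bar B_{R-3w}$ it must first enter $\bar B_{R-w}$, at some site $x$. It must then leave $B(x,w)\subset\bar B_R$ without settling. By Lemma \ref{lemescape}, this has conditional probability at most $1/4$. Hence
\begin{equation}\label{app2}
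P\big(\cN(R)\le M,\ \cN(R-3w)>M/2\big)\le Ce^{-cM}.
\end{equation}

Start from $R=m/2$ and apply \eqref{app2} with $M=2M_0,M_0,M_0/2,\dots$, as long as $M>m^{4/3}$. The radius decreases in total by at most $C\sqrt{M_0}$, which is at most $m/4$ if $b$ is small. Together with \eqref{app1}, this gives
\begin{equation}\label{app3}
P\big(\cN(m/4)>m^{4/3},\ |A\cap B(z,m)|\le bm^2\big)\le Ce^{-cm^{4/3}}.
\end{equation}

Finally take $M=m^{4/3}$, so that $w=w_0m^{2/3}$. Consider the first $\lfloor M\rfloor$ particles to visit $\bar B_{m/4}$. To reach $\bar B_{m/8}$, such a particle must cross $\lfloor m/(24w)\rfloor$ shells of width $3w$. By the argument above, it does so with conditional probability at most $e^{-cm^{1/3}}$.

If $z\in A$, the particle that settled at $z$ arrived from outside $B(z,m)$ along occupied sites. So $\cN(m/8)\ge q$, where $q=\lceil m/8\rceil$. A union bound over the choice of these $q$ particles gives
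$$P\big(z\in A,\ \cN(m/4)\le M\big)\le M^qe^{-cm^{1/3}q}\le e^{-c'm^{4/3}}.$$
Adding this to \eqref{app3} proves the lemma.
\end{proof}

\end{document}
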